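\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,array,hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathfrak d}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}

\title[Anomalous dissipation under smooth forcing]{Anomalous dissipation in bounded domains under smooth forcing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

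\begin{abstract}
We construct solutions of the three-dimensional Navier--Stokes equations in an arbitrary smooth bounded domain whose mean energy dissipation tends to a positive constant as the viscosity vanishes. The velocities are uniformly bounded and the body forces are bounded in $C^\infty$. The solutions start from rest and become time periodic, and in the periodic regime the forces converge in $C^\infty$. Earlier examples of anomalous dissipation used forces that are not uniformly Lipschitz. Our solutions vanish near the wall, so they satisfy Kato's condition. The proof rests on a short wave of order-one amplitude whose self-interaction cancels to leading order and whose linearized equations are triangular.
\end{abstract}

\maketitle

\section{Introduction}

A viscous incompressible fluid in a smooth bounded domain $\Omega\subset\R^3$, stirred by a body force $f^\nu$, obeys
\begin{equation}\label{NS}
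\left\{\begin{aligned}
&\p_tu^\nu+{\rm div}(u^\nu\otimes u^\nu)+\na P^\nu=\nu\Delta u^\nu+f^\nu,\\
&{\rm div}\,u^\nu=0,\qquad u^\nu|_{\p\Omega}=0.
\end{aligned}\right.
\end{equation}
Its mean energy and mean dissipation rate up to time $T$ are measured by
\[
\cE_T(u^\nu)=\frac1T\int_0^T\|u^\nu\|_{L^2}^2\,dt,\qquad
\cD_T(u^\nu)=\frac\nu T\int_0^T\|\na u^\nu\|_{L^2}^2\,dt .
\]
The zeroth law of turbulence is the assertion that, for a fluid stirred at large scales,
\begin{equation}\label{zeroth}
\limsup_{\nu\to0}\lim_{T\to\infty}\cE_T(u^\nu)<\infty
\qquad\text{and}\qquad
\liminf_{\nu\to0}\lim_{T\to\infty}\cD_T(u^\nu)>0 .
\end{equation}
It is the starting point of the theories of Kolmogorov and Onsager; see \cite{Frisch,Drivas}. Doering and Foias \cite{DF} proved the corresponding upper bound on the dissipation for smooth forces on the torus. The lower bound is still an empirical statement \cite{Protas}.

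Much is known about conditions that exclude anomalous dissipation on a finite time interval. When the Euler solution is smooth, Kato \cite{Kato} showed that the dissipation vanishes, and the inviscid limit holds, exactly when the dissipation in a wall layer of width $O(\nu)$ vanishes. For rough flows the relevant threshold is Onsager's exponent $1/3$ \cite{CET,Isett}, and criteria in domains with boundary were given in \cite{DN,BTW}. Chen, Liang and Wang \cite{CLW} joined the two points of view. They proved that Kato's condition rules out anomalous dissipation if the velocities are bounded in $L^3_tB^{\alpha,\infty}_3$ with $\alpha>1/3$ outside the layer, and if velocity and pressure obey uniform bounds inside it. Such criteria restrict the ways in which dissipation can survive. They leave open whether it does.

The known examples use rough forces. Bru\`e and De Lellis \cite{BDL} obtained anomalous dissipation in finite time with forces bounded in $C^\alpha$ for every $\alpha<1$. Later works reached Onsager-critical velocities \cite{BCCDS,CP}, time-independent forces \cite{JS} and other geometries \cite{Li}. Cheskidov \cite{Ch} proved \eqref{zeroth} for time-periodic solutions whose forces converge in $C^0_tL^2_x$. All these flows are $2\frac12$-dimensional: the force drives a planar flow at finer and finer scales, and this flow mixes the third component of the velocity. To our knowledge, \eqref{zeroth} has not been established in a bounded domain or on the torus for any family of uniformly Lipschitz forces.

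In this paper we prove \eqref{zeroth} for forces that are uniformly smooth and converge in $C^\infty$. The energy is then injected at scales of order one, and the fluid itself carries it to the dissipative scale. Table \ref{tab} gives a comparison.

\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|l|c|c|c|}
\hline
 & regime & forces bounded in & domain\\ \hline
Bru\`e--De Lellis \cite{BDL} & finite time & $C^0_tC^\alpha_x$, $\alpha<1$ & $\T^3$\\ \hline
Cheskidov \cite{Ch} & long-time average & $C^0_tL^2_x$ & $\T^3$\\ \hline
Theorem \ref{main} & long-time average & $C^k_{t,x}$ for all $k$ & any\\ \hline
\end{tabular}\medskip
\caption{Examples of anomalous dissipation}\label{tab}
\end{table}

Let $H$ be the $L^2$ closure of the divergence-free fields in $C_c^\infty(\Omega)$. A \emph{Leray--Hopf solution} is a weak solution of \eqref{NS} in $C_w([0,\infty);H)\cap L^2_{\rm loc}([0,\infty);H^1_0)$ such that, for all $t>0$,
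\[
\frac12\|u(t)\|_{L^2}^2+\nu\int_0^t\|\na u\|_{L^2}^2\,ds\le\frac12\|u(0)\|_{L^2}^2+\int_0^t\!\!\int_\Omega f\cdot u\,dx\,ds .
\]
A smooth solution is the only Leray--Hopf solution with its datum and force \cite{Sohr}. Our main theorem reads as follows.

\begin{theorem}\label{main}
Let $\Omega\subset\R^3$ be a smooth bounded domain. There are a compact set $K\subset\Omega$, a smooth force $f$ that is $4\pi$-periodic in time, and constants $\cE_*,\cD_*>0$ with the following property. For every sufficiently small $\nu>0$ there are a time $T_\nu$ and a smooth solution $(u^\nu,P^\nu,f^\nu)$ of \eqref{NS} on $[0,\infty)\times\Omega$, supported in $[0,\infty)\times K$, such that:
\begin{enumerate}
\item[(i)] $u^\nu(0)=0$, and for every $k$,
\[
\sup_\nu\|u^\nu\|_{L^\infty([0,\infty)\times\Omega)}<\infty,\qquad
\sup_\nu\|f^\nu\|_{C^k([0,\infty)\times\Omega)}<\infty ;
\]
\item[(ii)] $u^\nu$ and $f^\nu$ are $4\pi$-periodic for $t\ge T_\nu$, and for every $k$,
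\[
\lim_{\nu\to0}\|f^\nu-f\|_{C^k([T_\nu,\infty)\times\Omega)}=0 ;
\]
\item[(iii)] as $\nu\to0$, uniformly for $t\ge T_\nu$,
\[
\|u^\nu(t)\|_{L^2}^2\to\cE_*,\qquad \nu\|\na u^\nu(t)\|_{L^2}^2\to\cD_* .
\]
\end{enumerate}
In particular \eqref{zeroth} holds.
\end{theorem}

\begin{remark}
The solutions have compact support, so the theorem also holds on $\T^3$ and $\R^3$. The Reynolds number tends to infinity, while the dissipation divided by the cube of the root-mean-square velocity tends to a positive constant. This is the scaling of the upper bound in \cite{DF}.
\end{remark}

\begin{remark}
Velocity and pressure vanish near $\p\Omega$. Kato's condition and the near-wall hypotheses of \cite{CLW} therefore hold trivially. In the long-time regime they do not prevent anomalous dissipation, even for bounded velocities and smooth forces. What fails is the interior regularity: $u^\nu$ has an oscillation of order-one amplitude and wavelength $\sqrt\nu$.
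\end{remark}

\begin{remark}
The order of limits in \eqref{zeroth} matters, since $T_\nu\to\infty$, although more slowly than any power of $1/\nu$. We obtain no anomaly on a fixed time interval from strongly convergent data, and we do not decide Kato's problem on the inviscid limit. The forces in Theorem \ref{main} converge but depend on $\nu$. Theorem \ref{fixed} removes this dependence, at the price of averaging along times that depend on $\nu$. The case of a single time-independent force is not settled here.
\end{remark}

The solution consists of a smooth mean flow and one short wave. On the support of the wave the mean flow is linear in the horizontal variables, and it amplifies the wave at a rate of order one. At wavelength $\sqrt\nu$ viscosity damps the wave at the same rate. The wave thus dissipates at a rate of order one the energy that it draws from the mean flow. Its averaged Reynolds stress is smooth, so a smooth force can balance it.

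The difficulty is that the force has to cancel every oscillating error, and so these errors must be smaller than all powers of $\nu$. For a wave of order-one amplitude, geometric optics is fully nonlinear and in general unstable; see \cite{Cheverry}. Three observations resolve this. First, a wave with a single harmonic and a spatially constant polarization generates no second harmonic at leading order, whatever its envelope. Second, if the polarization is an eigenvector of the amplification matrix, the linearized equations are triangular. Each diagonal block is dissipative in a suitable norm, except for the first harmonic. Third, the first harmonic needs no solvability condition if the fluid drifts slowly through the region occupied by the wave. Each horizontal slice enters with a negligible wave and leaves with a negligible wave.

Several ingredients are classical. Plane waves on linear flows, including rotating elliptical ones, are due to Craik and Criminale \cite{CC,Craik}, and their localized versions to \cite{LH,FV}. Short waves held at marginal stability by viscosity, with one dominant harmonic, appear in the formal theories of G\"ortler vortices and convection \cite{HL,BB}. Seeding waves by a negligible force, letting the flow amplify them and viscosity damp them, is an idea we take from the blowup construction \cite{OpenAI}. The weighted norm in Section \ref{sec:pre} comes from the stability theory of Kolmogorov flow \cite{MS,BW}, and the use of absence of eigenfunctions follows \cite{CKRZ,LX}.

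Section \ref{sec:pre} defines the mean flow and proves the linear estimates. Section \ref{sec:wave} constructs the wave to all orders. Theorem \ref{main} is proved in Section \ref{sec:proof}, and Section \ref{sec:fixed} treats a force independent of the viscosity.

\section{Preliminaries}\label{sec:pre}

If $(u,P,f)$ solves \eqref{NS}, then $\lambda u(t,x/\lambda)$ solves it with viscosity $\lambda^2\nu$, pressure $\lambda^2P(t,x/\lambda)$ and force $\lambda f(t,x/\lambda)$. After such a scaling and a translation, it suffices to construct solutions on $\R^3$ supported in the ball $B_5$. We write $x=(x_h,x_3)$ and $\T=\R/2\pi\mathbb Z$. Throughout, $\nu$ is small and constants do not depend on it.

\subsection{The mean flow}
Set
\[
\eps=\sqrt\nu,\qquad\Lambda=\log(1/\eps),\qquad W=\eps\big\lfloor\eps^{-1}e^{-\sqrt\Lambda}\big\rfloor .
\]
The number $W$ will be the speed of the drift. For all $k$ and all $\delta>0$,
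\begin{equation}\label{W}
W/\eps\in\mathbb N,\qquad W\Lambda^k\to0,\qquad W^{-1}\le C_\delta\,\eps^{-\delta}.
\end{equation}
Let $b(s)=\exp(-1/(1-s^2))$ for $|s|<1$, and $b=0$ elsewhere. Fix a smooth function $\theta$ with values in $[0,1]$, equal to $0$ on $(-\infty,\frac12]$ and to $1$ on $[1,\infty)$. Define
\begin{equation}\label{sigma}
\begin{aligned}
b_\nu(s)&=b(0)\exp\int_0^s\theta\big(\Lambda^2(1-r^2)\big)(\log b)'(r)\,dr,\\
\sigma(s)&=1+W(\log b_\nu)'(s).
\end{aligned}
\end{equation}
Then $0<b_\nu\le1$, and $b_\nu=b$ where $1-s^2\ge\Lambda^{-2}$. Moreover
\begin{equation}\label{bnu}
b_\nu\le e^{-\Lambda^2}\ \text{ where }1-s^2\le\Lambda^{-2},\qquad
|\p_s^k\log b_\nu|\le C_k\Lambda^{2k+2}\quad(k\ge1).
\end{equation}
Hence $b_\nu\to b$ and $\sigma\to1$ in every $C^k(\R)$. We assume $\frac12\le\sigma\le\frac32$. From now on $b_\nu$ and $\sigma$ are evaluated at $x_3$.

Let $R(t)$ be the rotation by the angle $t$ about the $x_3$ axis, and let $Jx=(-x_2,x_1,0)$. We use the same letters for their restrictions to the horizontal plane. Write
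\begin{equation}\label{frame}
u\big(t,R(-t/2)x\big)=R(-t/2)\,\tilde u(t,x),
\end{equation}
and similarly for the force and the scalar pressure. The momentum equation becomes $\cN(\tilde u,\tilde P)=\tilde f$, where
\[
\cN(\tilde u,\tilde P):=\p_t\tilde u+\big(\tilde u+\tfrac12Jx\big)\cdot\na\tilde u-\tfrac12J\tilde u+\na\tilde P-\nu\Delta\tilde u .
\]
We work in this frame until Section \ref{sec:proof}. Put $\gamma=-\sigma^2-W\sigma'$ and
\begin{equation}\label{B}
B(x_3)=\begin{pmatrix}-\sigma&\gamma-1\\1&\sigma\end{pmatrix},
\qquad\text{so that}\qquad
B-J=\begin{pmatrix}-\sigma&\gamma\\0&\sigma\end{pmatrix}.
\end{equation}
Since $B-\frac12J$ is trace free, $(B-\frac12J)x_h=\na_h^\perp\Psi$ for a function $\Psi$ that is a quadratic form in $x_h$. Fix $\chi_0\in C_c^\infty(B_5)$ with $\chi_0=1$ on $B_4$. The mean flow is
\[
U=\big(\na_h^\perp(\chi_0\Psi),0\big)+\tfrac12W\,{\rm curl}(\chi_0Jx).
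\]
It is independent of $t$ and divergence free, and
\begin{equation}\label{U}
U+\tfrac12Jx=(Bx_h,W)\qquad\text{on }B_4 .
\end{equation}
As $\nu\to0$ it converges in $C^\infty$ to the field $U_*$ obtained by setting $\sigma=1$ and $W=0$.

The derivative along the flow \eqref{U} is $D=\p_t+Bx_h\cdot\na_h+W\p_3$. Let $X=(x_1+\sigma x_2,\,x_2)$. By \eqref{B},
\[
DX_2=x_1+\sigma x_2=X_1,\qquad
DX_1=(\gamma-1+\sigma^2+W\sigma')x_2=-X_2 .
\]
Thus $Y=R(-t)X$ and $y=x_3-Wt$ are Lagrangian labels. In the coordinates $(t,Y,y)$,
\begin{equation}\label{labels}
D=\p_t,\qquad\p_1=e(t)\cdot\na_Y,\qquad e(t)=(\cos t,-\sin t).
\end{equation}
On $\{|X|\le1\}$ the derivatives of this change of variables and of its inverse are bounded, uniformly in $t$ and $\nu$.

\subsection{Estimates for a transport operator}
We consider functions of $Z\in\T$, with Fourier modes indexed by $j$. We treat two cases at once:
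\begin{equation}\label{cases}
\text{(a)}\quad j_0=1,\ \ m_j=1;\qquad\qquad\text{(b)}\quad j_0=2,\ \ m_j=\frac{j^2}{j^2-1}.
\end{equation}
Let $\Pi$ be the projection onto the modes $|j|\ge j_0$, and let $m$ be the Fourier multiplier $m_j$ on its range. Put $\cK q=\Pi(q\cos Z)$.

\begin{lemma}\label{noeig}
For every $\delta>0$ there is $C_\delta$ such that, for all $\lambda\in\R$ and all $q=\Pi q\in H^1(\T;\mathbb C)$,
\[
\|q\|_{L^2}\le\delta\|q\|_{H^1}+C_\delta\|(\cK-\lambda m)q\|_{H^{-1}} .
\]
\end{lemma}

\begin{proof}
Otherwise there are $\lambda_n$ and $q_n$ with $\|q_n\|_{L^2}=1$, $\|q_n\|_{H^1}\le1/\delta$ and $(\cK-\lambda_nm)q_n\to0$ in $H^{-1}$. Along a subsequence, $q_n\to q\ne0$ in $L^2$. Since $mq\neq0$, the $\lambda_n$ are bounded, and so $\cK q=\lambda mq$ for some real $\lambda$. As $m\ge1$,
\[
|\lambda|\,\|q\|_{L^2}^2\le\Big|\int_\T|q|^2\cos Z\,dZ\Big|<\|q\|_{L^2}^2 ,
\]
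that is, $|\lambda|<1$. For $j\ge j_0$ the Fourier coefficients of $q$ satisfy $q_{j+1}+q_{j-1}=2\lambda m_jq_j$, with $q_{j_0-1}=0$. The matrix sending $(q_j,q_{j-1})$ to $(q_{j+1},q_j)$ is invertible and equals
\[
\begin{pmatrix}2\lambda&-1\\1&0\end{pmatrix}+O(j^{-2}).
\]
The constant matrix is conjugate to a rotation. In a norm that it preserves, each step with $j$ large multiplies the length by at least $1-Cj^{-2}$. A nonzero solution therefore cannot tend to zero. Hence $q_j=0$ for $j\ge j_0$, and likewise for $j\le-j_0$. This is a contradiction.
\end{proof}

For functions of $(t,Y,Z)$ let $\|\cdot\|_{n,l}$ be the norm of $L^2_tH^n_YH^l_Z$. In the rest of this section $\na=\na_Y$.

\begin{lemma}\label{freeze}
Let $V:\R\times\R^2\to\R^2$ be bounded and Lipschitz, and let $P_0=m\p_t+\cK\,V\cdot\na$. For every $\delta>0$ there is a constant $C$, depending only on $\delta$ and $\|V\|_{W^{1,\infty}}$, such that
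\[
\|V\cdot\na h\|_{0,0}\le\delta\|\na h\|_{0,1}+C\big(\|P_0h\|_{0,-1}+\|h\|_{0,1}\big)
\]
for every $h=\Pi h$ on $\R\times\R^2\times\T$ for which the right side is finite.
\end{lemma}

\begin{proof}
First let $V$ be constant. Take the Fourier transform in $(t,Y)$, with dual variables $(\tau,\xi)$. Where $V\cdot\xi\ne0$, apply Lemma \ref{noeig} with $\lambda=-\tau/(V\cdot\xi)$ and multiply by $|V\cdot\xi|$. Plancherel's theorem gives, for any $\delta'>0$,
\begin{equation}\label{const}
\|V\cdot\na h\|_{0,0}\le\delta'\|V\cdot\na h\|_{0,1}+C_{\delta'}\|P_0h\|_{0,-1}.
\end{equation}

In general, take a partition of unity $\sum_i\chi_i^2=1$ on $\R\times\R^2$ whose supports have diameter at most $\rho$ and bounded overlap, and whose first derivatives are $O(1/\rho)$. Apply \eqref{const} to $\chi_ih$, with $V$ replaced by its value at a point of ${\rm supp}\,\chi_i$. Freezing $V$ costs $C\rho\|\chi_i\na h\|_{0,0}$. The terms in which $\chi_i$ is differentiated contain no derivative of $h$ in $t$ or $Y$. Summing the squares, we find
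\[
\|V\cdot\na h\|_{0,0}\le C\big(\delta'+(1+C_{\delta'})\rho\big)\|\na h\|_{0,1}+CC_{\delta'}\|P_0h\|_{0,-1}+C_{\delta',\rho}\|h\|_{0,1}.
\]
Choose $\delta'$ small, and then $\rho$ small.
\end{proof}

\subsection{Estimates uniform in time}
Let $I=[t_0,t_1]$ and $\p_e=e(t)\cdot\na$. Let $A(t,Y)\ge0$ be smooth and supported in $|Y|\le1$. Let $\kappa(t)$ be smooth, with
\begin{equation}\label{kappa}
j^2+\kappa(t)\ge\tfrac12j^2\qquad\text{for }|j|\ge j_0 .
\end{equation}
Define
\begin{equation}\label{P}
Pq=m\big(\p_t-\p_Z^2+\kappa\big)q+\Pi\big(A\cos Z\;\p_eq-\p_eA\,\sin Z\;\p_Zq\big).
\end{equation}

\begin{lemma}\label{linear}
Let $g=\Pi g$ be smooth on $I\times\R^2\times\T$ and supported in $|Y|\le1$. The problem $Pq=g$, $q(t_0)=0$ has a unique smooth solution $q=\Pi q$. It is supported in $|Y|\le1$, and for all $n,l\ge0$,
\begin{equation}\label{unif}
\|q\|_{n,l}\le C\|g\|_{n+l,l}.
\end{equation}
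The constant depends on $n$, $l$, and on the suprema of $|\kappa|$, $|\p_tA|$ and finitely many $|\na^iA|$. It does not depend on $I$.
\end{lemma}

No smallness of $A$ is required. A direct energy estimate would give bounds that grow exponentially in time once $n$ is large. Lemma \ref{freeze} removes this growth.

\begin{proof}
The vector field $(Ae\cos Z,\,-\p_eA\sin Z)$ is divergence free in $(Y,Z)$. The second term in \eqref{P} is therefore skew-symmetric on the range of $\Pi$. Truncating to finitely many modes $j$ gives a symmetric hyperbolic system in $Y$. Gronwall's inequality bounds its solution in every $H^n_YL^2_Z$ on bounded time intervals, independently of the truncation. This yields a unique solution. It is smooth in $Z$ by \eqref{Zreg} below, and in $t$ by the equation. Where $|Y|>1$ each mode solves a homogeneous ordinary differential equation, so $q=0$ there.

To prove \eqref{unif} we extend the problem to $t\in\R$. Put $g=0$ outside $I$, and extend $\kappa$ by constants. Put $A(t)=A(t_0)$ for $t<t_0$, and $A(t)=(t_1+1-t)_+A(t_1)$ for $t>t_1$. The solution is unchanged on $I$. It vanishes before $t_0$ and decays exponentially after $t_1+1$, so all the norms below are finite.

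By skew-symmetry and \eqref{kappa}, pairing $Ph$ with $h$ gives
\begin{equation}\label{energy}
\|h\|_{0,1}\le C\|Ph\|_{0,0}
\end{equation}
whenever $h$ is $q$ or one of its $Y$-derivatives. We prove by induction on $n$ that
\begin{equation}\label{ind}
\|q\|_{n,1}\le C_n\|g\|_{n,0}.
\end{equation}
The case $n=0$ is \eqref{energy}. Let $n\ge1$ and assume \eqref{ind} for $n-1$. Apply $n$ derivatives in $Y$ to $Pq=g$. The only commutator terms that contain $n$ derivatives of $q$ in $Y$ are those in which exactly one derivative falls on the coefficient $A\cos Z$. All others are bounded by $C\|q\|_{n-1,1}$. Thus \eqref{energy} gives
\begin{equation}\label{top}
\|q\|_{n,1}\le C\|g\|_{n,0}+C\sum_{|\beta|=n-1}\big\||\na A|\,\p_e\p_Y^\beta q\big\|_{0,0}.
\end{equation}
Let $h=\p_Y^\beta q$ with $|\beta|=n-1$, and let $V=Ae$. The equation for $h$ and the induction hypothesis show that
\[
\|P_0h\|_{0,-1}+\|h\|_{0,1}\le C\big(\|g\|_{n,0}+\|q\|_{n-1,1}\big)\le C\|g\|_{n,0}.
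\]
Since $A\ge0$, we have $|\na A|^2\le2\|\na^2A\|_{L^\infty}A$. Hence $|\na A|\le\delta+C_\delta A$ for every $\delta>0$. Lemma \ref{freeze}, used with $\delta/C_\delta$ in place of $\delta$, yields
\begin{align*}
\big\||\na A|\,\p_eh\big\|_{0,0}&\le\delta\|\na h\|_{0,0}+C_\delta\|V\cdot\na h\|_{0,0}\\
&\le2\delta\|q\|_{n,1}+C_\delta'\|g\|_{n,0}.
\end{align*}
For small $\delta$ the first term is absorbed in \eqref{top}. This proves \eqref{ind}.

Finally, regard the second term in \eqref{P} as a source. Each mode then solves an ordinary differential equation with damping at least $j^2/2$. Hence
\begin{equation}\label{Zreg}
\|q\|_{n,l+1}\le C\big(\|g\|_{n,l-1}+\|q\|_{n+1,l}\big),\qquad l\ge1 .
\end{equation}
Induction on $l$ gives \eqref{unif}.
\end{proof}

\section{The short wave and its correctors}\label{sec:wave}

We use profiles $F(t,x,Z)$, which will be evaluated at $Z=y/\eps=(x_3-Wt)/\eps$. Under this substitution $\eps\p_3$ becomes
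\[
\dd=\p_Z+\eps\p_3 ,
\]
while $D$ is unchanged because $Dy=0$. Let $\langle F\rangle$ be the average of $F$ in $Z$, and let $\Pi_*F=F-\langle F\rangle$.

Given real profiles $\Phi=(\psi,\phi,p)$ with zero average, supported in $B_4$, set
\begin{equation}\label{w}
w=(v,\eta,\eps\zeta),\qquad v=\dd\psi,\qquad\eta=\dd\phi,\qquad\zeta=-\p_1\psi-\p_2\phi .
\end{equation}
After the substitution, $w$ is exactly divergence free. The operators $w\cdot\na$ and $\nu\Delta$ become
\[
\cT=v\p_1+\eta\p_2+\zeta\dd,\qquad\cL=\dd^2+\eps^2\Delta_h .
\]
By \eqref{B} and \eqref{U},
\begin{equation}\label{split}
\cN(U+w,p)=\cN(U,0)+\langle\cT w\rangle+\big(E_1,E_2,\eps^{-1}E_3\big),
\end{equation}
where $E=E(\Phi)$ has zero average and is given by
\begin{equation}\label{E}
\begin{aligned}
E_1&=(D-\sigma-\cL)v+\gamma\eta+\eps(B'x_h)_1\zeta+\Pi_*\cT v+\p_1p,\\
E_2&=(D+\sigma-\cL)\eta+\eps(B'x_h)_2\zeta+\Pi_*\cT\eta+\p_2p,\\
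E_3&=\dd p+\eps^2\big((D-\cL)\zeta+\Pi_*\cT\zeta\big).
\end{aligned}
\end{equation}
The first two terms on the right of \eqref{split} do not oscillate, and the force will absorb them. Our task is to make $E$ small.

Fix three smooth functions:
\begin{itemize}
\item a radial function $a\ge0$ on $\R^2$, not identically zero and supported in the unit disc;
\item a function $\chi\ge0$ on $\R$, with $\chi(y)=1$ for $y\le-4$ and $\chi(y)=0$ for $y\ge-3$;
\item a function $\vartheta=\vartheta(x_3)$, supported in $(-2,2)$ and equal to $1$ on $[-1,1]$.
\end{itemize}
The envelope of the wave and the leading profile are
\begin{equation}\label{A}
A=b_\nu(x_3)\,\chi(y)\,a(X),\qquad\Phi_0=(\psi_0,0,0),\qquad\psi_0=A\sin Z .
\end{equation}
Note that $a(X)=a(Y)$. The factor $\chi$ serves only to start the solution from rest.

\begin{definition}\label{adm}
A family of smooth profiles $F=F^\nu(t,x,Z)$, defined for $t\in\R$ and $|x_3|<3$, is \emph{admissible} if:
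\begin{enumerate}
\item[(A1)] $F=0$ where $|X|>1$ and where $y>-3$;
\item[(A2)] $\p_tF=0$ where $y<-4$, the derivative being taken at fixed $(x,Z)$;
\item[(A3)] $|\p^\beta F|\le C_{\beta,\delta}\,\eps^{-\delta}\,b_\nu(x_3)$ for every multi-index $\beta$ in $(t,x,Z)$ and every $\delta>0$.
\end{enumerate}
\end{definition}

Admissible profiles are stable under sums, products, differentiation and $\Pi_*$. They are also stable under multiplication by the coefficients in \eqref{E}, and under $\p_Z^{-1}$ on functions with zero average. By \eqref{bnu}, $\Phi_0$ is admissible, and (A3) is equivalent to the bounds $|\p^\beta(F/b_\nu)|\le C_{\beta,\delta}\eps^{-\delta}$. These bounds may be checked in the coordinates $(t,Y,y,Z)$. If $F$ is admissible, then $\vartheta F$ is supported in $B_4$, since $|x_h|\le\frac52|X|$.

This section is devoted to the following statement.

\begin{proposition}[Solution to all orders]\label{allorders}
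There are admissible profiles $\Phi_1,\Phi_2,\dots$ with zero average such that, for every $N\geq1$, the sum $\Phi^N=\vartheta\sum_{n=0}^N\eps^n\Phi_n$ satisfies
\[
|\p^\beta E(\Phi^N)|\le C_{N,\beta,\delta}\,\eps^{N+1-\delta}
\]
for every multi-index $\beta$ and every $\delta>0$.
\end{proposition}

We regard $\sigma$, $\gamma$, $B$ and $W$ as coefficients. Then $E$ is a polynomial in the explicit parameter $\eps$. Let $E^0$ be its value at $\eps=0$, and let $L$ be the linearization of $E^0$ at $\Phi_0$. The proposition will follow from the next two lemmas.

\begin{lemma}[Leading order]\label{leading}
We have $E^0(\Phi_0)=0$. For this profile and $\eps=0$,
\begin{equation}\label{stress}
\langle\cT w\rangle=A\,\p_1A\;e_1 .
\end{equation}
\end{lemma}

\begin{proof}
Here $v=A\cos Z$, $\eta=p=0$ and $\zeta=-\p_1A\,\sin Z$. By \eqref{sigma}, $DA=(\sigma-1)A$. Hence $(D-\sigma-\p_Z^2)v=0$. Moreover
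\[
v\,\p_1v+\zeta\,\p_Zv=A\,\p_1A\,(\cos^2Z+\sin^2Z)=A\,\p_1A .
\]
This does not depend on $Z$, so $\Pi_*$ annihilates it. Thus $E^0_1=0$, and clearly $E^0_2=E^0_3=0$.
\end{proof}

\begin{lemma}[Linearized problem]\label{solve}
For every admissible $G=(G_1,G_2,G_3)$ with zero average there is an admissible $\Phi$ with zero average such that $L\Phi=\vartheta G$.
\end{lemma}

\begin{proof}
Write $\{F,h\}=\p_ZF\,\p_1h-\p_1F\,\p_Zh$. By \eqref{E}, the system $L\Phi=\vartheta G$ reads
\begin{align}
&\p_Zp=\vartheta G_3,\label{L3}\\
&(D+\sigma-\p_Z^2)\phi_Z+\Pi_*\{\psi_0,\phi_Z\}=\vartheta G_2-\p_2p=:H_2,\label{L2}\\
&(D-\sigma-\p_Z^2)\psi_Z+\Pi_*\big(\{\psi_0,\psi_Z\}+\{\psi,\p_Z\psi_0\}\big)=H_1,\label{L1}
\end{align}
where
\[
H_1=\vartheta G_1-\p_1p-\gamma\phi_Z-\Pi_*\big(\phi_Z\,\p_2\p_Z\psi_0-\p_2\phi\;\p_Z^2\psi_0\big).
\]
The system is triangular. In particular $\psi$ does not occur in \eqref{L2}, because the lower left entry of $B-J$ vanishes. Equation \eqref{L3} determines an admissible $p$.

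The remaining equations contain no derivative in the label $y$. We solve them on each slice $y=\text{const}$, during the time interval in which $|y+Wt|<3$. This interval has length $6/W$. We take all unknowns to be zero while $x_3\le-2$, where the sources vanish. We shall use the identity
\begin{equation}\label{conj}
D(b_\nu h)=b_\nu\,(D+\sigma-1)h .
\end{equation}
By \eqref{labels}, $\{\psi_0,h\}=A\cos Z\,\p_eh-\p_eA\,\sin Z\,\p_Zh$. The function $A\ge0$ and its derivatives of each order are bounded, uniformly in $\nu$ and $y$.

\smallskip
\emph{Step 1: the transverse component.}
By \eqref{conj}, equation \eqref{L2} is $P(\phi_Z/b_\nu)=H_2/b_\nu$. Here $P$ is the operator \eqref{P} in case (a) of \eqref{cases}, with $\kappa=2\sigma-1\ge0$.

The derivatives of $H_2/b_\nu$ are $O(\eps^{-\delta})$ for every $\delta>0$. By \eqref{W}, so are their $L^2$ norms over the time interval. Lemma \ref{linear} therefore gives the same bound for every norm $\|\phi_Z/b_\nu\|_{n,l}$, uniformly in $y$. The solution depends smoothly on $y$. Its derivative in $y$ solves the same equation, with a source made of $\p_y(H_2/b_\nu)$ and of terms already estimated. By induction, all $y$-derivatives obey such bounds. Derivatives in $t$ are then read from the equation. Sobolev's inequality in $(t,Y,Z)$ gives (A3).

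Property (A1) follows from the support statement in Lemma \ref{linear} and from uniqueness. The region $y<-4$ is a union of slices and is invariant under forward translations in time. There the coefficients and the source, written in the variables $(t,x,Z)$, do not depend on $t$. Uniqueness gives (A2). Hence $\phi$ is admissible, and so is $H_1$.

\smallskip
\emph{Step 2: the higher harmonics of $\psi$.}
Both sides of \eqref{L1} have zero average, so we may differentiate it in $Z$ without losing information. Since $\p_Z^2\psi_0=-\psi_0$,
\[
\p_Z\big(\{\psi_0,\psi_Z\}+\{\psi,\p_Z\psi_0\}\big)=\{\psi_0,\psi_{ZZ}\}-\{\psi,\psi_0\}=\{\psi_0,q\},
\]
where $q=\psi_{ZZ}+\psi$. Thus \eqref{L1} is equivalent to
\begin{equation}\label{vort}
(D-\sigma-\p_Z^2)\psi_{ZZ}+\{\psi_0,q\}=\p_ZH_1 .
\end{equation}
The function $q$ contains only the modes $|j|\ge2$. On these modes $\psi_{ZZ}=mq$, with $m$ as in case (b) of \eqref{cases}. Projecting \eqref{vort} onto them and using \eqref{conj}, we obtain the closed equation
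\[
P(q/b_\nu)=\Pi\,\p_ZH_1/b_\nu ,
\]
in case (b) with $\kappa=-1$. Condition \eqref{kappa} holds because $j^2-1\ge\frac34j^2$ for $|j|\ge2$. As in Step 1, there is an admissible solution $q$. It determines the modes $\psi_j=q_j/(1-j^2)$ for $|j|\ge2$.

\smallskip
\emph{Step 3: the first harmonic of $\psi$.}
The zero mode of \eqref{vort} holds automatically, since $q$ has no modes $j=\pm1$. By \eqref{conj}, the modes $j=\pm1$ of \eqref{vort} read
\[
D(\psi_j/b_\nu)=\big(\{\psi_0,q\}-\p_ZH_1\big)_j\big/b_\nu .
\]
The right side is known. We integrate it in time at fixed $(Y,y)$. This loses a factor at most $6/W$, which (A3) allows by \eqref{W}. Properties (A1) and (A2) follow as before. All the operations above preserve real-valued functions.
\end{proof}

\begin{proof}[Proof of Proposition \ref{allorders}]
Expand $E(\sum_n\eps^n\Phi_n)$ in powers of $\eps$. The coefficient of $\eps^0$ vanishes by Lemma \ref{leading}. For $n\ge1$ the coefficient of $\eps^n$ has the form $L\Phi_n-G^{(n)}$. Here $G^{(n)}$ has zero average and is a finite sum of linear and bilinear differential expressions in $\Phi_0,\dots,\Phi_{n-1}$. If these profiles are admissible, so is $G^{(n)}$. Lemma \ref{solve} then provides $\Phi_n$ with $L\Phi_n=\vartheta G^{(n)}$.

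For $|x_3|\le1$ we have $\vartheta=1$. There $E(\Phi^N)$ is a finite sum of admissible profiles multiplied by powers $\eps^n$ with $n\ge N+1$. For $|x_3|\ge1$, by (A3) and \eqref{bnu}, every derivative of $\Phi^N$ is $O(\eps^{-1}e^{-\Lambda^2})$. This is smaller than any power of $\eps$, and the same then holds for $E(\Phi^N)$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

Fix a smooth function $\rho(t)$, equal to $0$ for $t\le\frac12$ and to $1$ for $t\ge1$. For $N\ge1$ let $w^N$ and $p^N$ be the wave \eqref{w} and the pressure associated with $\Phi^N$. Define
\begin{equation}\label{sol}
\tilde u=\rho U+w^N\big|_{Z=y/\eps},\qquad\tilde P=p^N\big|_{Z=y/\eps},\qquad\tilde f=\cN(\tilde u,\tilde P).
\end{equation}
These fields are smooth and supported in $B_5$, and ${\rm div}\,\tilde u=0$. By the definition of $\tilde f$, the change of frame \eqref{frame} turns them into an exact solution of \eqref{NS}.

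If $t\le1$ and $|x_3|\le2$, then $y>-3$. By (A1), the wave therefore vanishes for $t\le1$. In particular the solution starts from rest, and \eqref{split} applies wherever the wave is present.

Set $T_\nu=7/W$. For $t\ge T_\nu$ and $|x_3|<3$ we have $y<-4$, so the profiles do not depend on $t$ by (A2). The phase $(x_3-Wt)/\eps$ is $2\pi$-periodic in $t$ modulo $2\pi$, by \eqref{W}. The frame \eqref{frame} has period $4\pi$. Hence the solution and the force are $4\pi$-periodic for $t\ge T_\nu$.

\subsection{Convergence of the forces}
Put
\[
g^\nu=\cN(\rho U,0)+\vartheta^2A\,\p_1A\;e_1 .
\]
By \eqref{stress} and (A3), every derivative of $\langle\cT w^N\rangle-\vartheta^2A\,\p_1A\,e_1$ is $O(\eps^{1-\delta})$. This difference does not depend on $Z$. The last term in \eqref{split} does depend on $Z$, and after the substitution each derivative in $(t,x)$ costs at most a factor $C\eps^{-1}$. Proposition \ref{allorders} gives
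\begin{equation}\label{force}
\|\tilde f-g^\nu\|_{C^k([0,\infty)\times\R^3)}\le C_{N,k,\delta}\,\eps^{-\delta}\big(\eps+\eps^{N-k}\big).
\end{equation}
Also, by \eqref{w} and (A3), uniformly in $(t,x)$,
\begin{equation}\label{expansion}
\begin{aligned}
\tilde u&=\rho U+\vartheta A\cos(y/\eps)\,e_1+O(\eps^{1-\delta}),\\
\eps\na\tilde u&=-\vartheta A\sin(y/\eps)\,e_1\otimes e_3+O(\eps^{1-\delta}),
\end{aligned}
\end{equation}
with constants depending on $N$ and $\delta$.

We now let $N$ depend on $\nu$. Choose $\nu_N$ strictly decreasing to $0$ such that, for $\nu\le\nu_N$, the remainders in \eqref{expansion} and the left side of \eqref{force} with $k=N-1$ are at most $\eps^{1/2}$. For $\nu_{N+1}<\nu\le\nu_N$ use the solution of order $N$. Then $\tilde f-g^\nu\to0$ in every $C^k$. For each $k$ this difference is also bounded in $C^k$ over all $\nu\le\nu_1$. Indeed, \eqref{force} covers the finitely many ranges of $\nu$ with $N\le k$.

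The fields $g^\nu$ are bounded in every $C^k([0,\infty)\times\R^3)$, because $U$ and $\vartheta A$ are. For $t\ge T_\nu$ they do not depend on $t$, and they converge in $C^\infty$ to
\[
g=\big(U_*+\tfrac12Jx\big)\cdot\na U_*-\tfrac12JU_*+A_*\,\p_1A_*\;e_1,
\qquad A_*=b(x_3)\,a(x_1+x_2,x_2).
\]
Let $f(t,x)=R(-t/2)\,g(R(t/2)x)$. The change of frame \eqref{frame} is bounded on each $C^k$ for fields supported in $B_5$. Together with \eqref{expansion}, this proves (i) and (ii).

\subsection{Persistence of the dissipation}
The change of frame preserves the $L^2$ norms of the velocity and of its gradient. For $t\ge T_\nu$ the amplitude $\vartheta A$ is independent of $t$ and converges to $A_*$ in $C^1$. We square the expansions \eqref{expansion} and integrate. The terms containing $\cos(y/\eps)$ or $\cos(2y/\eps)$ are $O(\eps)$, by one integration by parts in $x_3$. Since $\nu=\eps^2$, we obtain, uniformly for $t\ge T_\nu$,
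\begin{align*}
\|u^\nu(t)\|_{L^2}^2&\to\cE_*:=\int|U_*|^2\,dx+\frac12\int A_*^2\,dx,\\
\nu\|\na u^\nu(t)\|_{L^2}^2&\to\cD_*:=\frac12\int A_*^2\,dx>0 .
\end{align*}
This proves (iii). The limits as $T\to\infty$ in \eqref{zeroth} exist by periodicity, and \eqref{zeroth} follows. \qed

\begin{remark}
The energy balance can be read off in the limit. On the support of $A_*$ the first component of $U_*$ has derivative $-1$ in $x_1$. Hence
\[
\int g\cdot U_*\,dx=\int A_*\,\p_1A_*\;U_*\cdot e_1\,dx=\frac12\int A_*^2\,dx=\cD_* .
\]
All the dissipated power is thus supplied by the smooth limit force acting on the smooth mean flow.
\end{remark}

\section{A force independent of the viscosity}\label{sec:fixed}

The forces of Theorem \ref{main} are uniformly smooth and act on a fluid at rest. They can therefore be arranged one after another into a single force.

\begin{theorem}\label{fixed}
Let $\Omega\subset\R^3$ be a smooth bounded domain, and let $\nu_n\to0$ be a sequence of sufficiently small viscosities. There is a force $F\in C^\infty([0,\infty)\times\overline\Omega)$, with all derivatives bounded, that has the following property. For each $n$, the system \eqref{NS} with viscosity $\nu_n$, force $F$ and zero initial datum has a Leray--Hopf solution $u_n$, and there are times $T_{n,i}\to\infty$ as $i\to\infty$, such that
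\[
\lim_{n\to\infty}\lim_{i\to\infty}\cE_{T_{n,i}}(u_n)=\cE_*,\qquad
\lim_{n\to\infty}\lim_{i\to\infty}\cD_{T_{n,i}}(u_n)=\cD_*>0 .
\]
\end{theorem}

\begin{remark}
The energy and the dissipation are averaged over the same intervals. We make no claim about averages along other sequences of times.
\end{remark}

\begin{proof}
We use two classical facts \cite{Sohr,Heywood}. For every datum in $H$ and every smooth bounded force there is a global Leray--Hopf solution. If the force is zero, this solution can be chosen so that it is eventually smooth up to the boundary, and so that it tends to zero uniformly, with all its derivatives, as $t\to\infty$. Note also that a Leray--Hopf solution on $[0,t]$, continued by a Leray--Hopf solution with datum $u(t)$, is again a Leray--Hopf solution.

Let $\bar\cE_n$ and $\bar\cD_n$ be the long-time averages of the solution $u^{\nu_n}$ of Theorem \ref{main}. They converge to $\cE_*$ and $\cD_*$. Let $n(1),n(2),\dots$ be a sequence in which every positive integer occurs infinitely often. Suppose that $F$ and all the $u_n$ are defined on $[0,t_i]$, with $F=0$ near $t_i$. We begin with $t_1=0$. Let $n=n(i)$. We extend $F$ and $u_n$ in three steps.

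\smallskip
(a) \emph{Stopping the fluid.} Continue $u_n$ with zero force, as a solution $(u,P)$ that is eventually smooth and decays. On an interval $[s,s+1]$ replace it by $(\lambda u,\lambda P)$, where $\lambda(t)=1-\rho(t-s)$. This solves \eqref{NS} with the force
\[
\lambda'u+(\lambda^2-\lambda)\,u\cdot\na u .
\]
For $s$ large, this force is smooth and its $C^i$ norm is at most $1$. At time $s+1$ the fluid is at rest.

\smallskip
(b) \emph{Running the periodic solution.} For $t\ge s+1$ put $F(t)=f^{\nu_n}(t-s-1)$ and $u_n(t)=u^{\nu_n}(t-s-1)$. The junction is smooth, since $f^{\nu_n}$ and $u^{\nu_n}$ vanish near time zero. The energy and the dissipation accumulated before time $s+1$ are finite. We can therefore choose $S_i\ge s+2$ so large that
\[
|\cE_{S_i}(u_n)-\bar\cE_n|+|\cD_{S_i}(u_n)-\bar\cD_n|\le1/i .
\]

\smallskip
(c) \emph{Switching off.} For $t\ge S_i$ multiply this force by $1-\rho(t-S_i)$, and set $t_{i+1}=S_i+2$. Continue $u_n$ from $S_i$ to $t_{i+1}$ as a Leray--Hopf solution with force $F$. Continue every other $u_{n'}$ from $t_i$ to $t_{i+1}$ in the same way.

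\smallskip
Fix $k$. The pieces of $F$ from steps (b) and (c) are uniformly bounded in $C^k$, by Theorem \ref{main}(i). Those from step (a) have $C^k$ norm at most $1$ for $i\ge k$, and only finitely many others occur. Hence all derivatives of $F$ are bounded. For each $n$, let $T_{n,1}<T_{n,2}<\cdots$ be the times $S_i$ with $n(i)=n$. Along these times the averages tend to $\bar\cE_n$ and $\bar\cD_n$, which completes the proof.
\end{proof}

\end{document}
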